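\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\stab}{Stab}
\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\out}{Out}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\defi}{d}
\newcommand{\nsg}{\trianglelefteq}
\renewcommand{\labelenumi}{$(\alph{enumi})$}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{thmmain}{Theorem \ref{main}}
\newtheorem*{thmsimple}{Theorem \ref{simple}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Approximate subgroups in finite Morley rank]{Approximate subgroups of groups of finite Morley rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

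\begin{abstract}
We prove the Helfgott--Lindenstrauss conjecture with polynomial bounds in every group of finite Morley rank: a finite symmetric set $A$ with $|A^3|\leqslant K|A|$ is covered by $K^{C}$ cosets of a finite-by-nilpotent group whose finite part lies in $A^{C}$. As a first step, we prove the product theorem in all infinite simple groups of finite Morley rank, without assuming the Algebraicity Conjecture. In particular, such a group is algebraic as soon as it contains one sufficiently general finite set with $|A^3|\leqslant |A|^{1+\varepsilon}$.
\end{abstract}

\maketitle

\section*{Introduction}

The Algebraicity Conjecture of Cherlin and Zilber predicts that the infinite simple groups of finite Morley rank are the Chevalley groups over algebraically closed fields. It holds for groups of even type \cite{abc} and is open in general (see \cite{tent} for a recent account). Hrushovski \cite{hr1} proposed to bring counting into the problem through the fixed points of a generic automorphism. U\u{g}urlu \cite{u} showed that if these fixed points form a pseudofinite group, then they have a definably dense normal subgroup which is a (twisted) Chevalley group. This line was continued in \cite{ku,kar,kuk}.

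That work starts from a subgroup which resembles a finite group. Here we start from a finite \emph{set} $A=A^{-1}\ni 1$ which is only approximately closed under multiplication, in the sense that the set $A^3$ of triple products satisfies $|A^3|\leqslant K|A|$. We ask what such sets look like in a group of finite Morley rank, and whether their presence forces a simple group to be algebraic.

For algebraic groups the first question is settled. Helfgott's growth theorem for $\mathrm{SL}_2(\mathbb F_p)$ \cite{hel} was extended to simple algebraic groups by Hrushovski \cite{hr2} for fixed $K$, and by Breuillard, Green and Tao \cite{bgt1} and Pyber and Szab\'o \cite{ps} for $K=|A|^{\varepsilon}$. The latter result is known as the \emph{product theorem}. In an arbitrary group, $A$ is covered by a number of cosets of a finite-by-nilpotent group which is bounded in terms of $K$. This was conjectured by Helfgott and Lindenstrauss and proved in \cite{bgt2}. The bound cannot be polynomial in general \cite[Section 3]{emps}, but Eberhard, Murphy, Pyber and Szab\'o \cite{emps} obtained a polynomial bound in $\GL_n$ over any field. Our main result shows that finite Morley rank is enough.

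\begin{thmmain}
For every group $G$ of finite Morley rank there is an integer $C$ with the following property. If $K\geqslant 2$ and $A$ is a finite symmetric subset of $G$ with $|A^3|\leqslant K|A|$, then there are subgroups $H\nsg\Delta\leqslant\langle A\rangle$ such that
\begin{enumerate}
\item $A$ is covered by at most $K^C$ left cosets of $\Delta$,
\item $\Delta/H$ is nilpotent of class at most $C$,
\item $H\subseteq A^C$.
\end{enumerate}
If $G$ interprets no infinite field of positive characteristic, then one can take $H=1$.
\end{thmmain}

Nothing is assumed about the simple sections of $G$. In particular, they may be of degenerate type. The proof rests on the following theorem, which also answers the second question.

\begin{thmsimple}
For every infinite simple group $G$ of finite Morley rank there are $\varepsilon>0$ and a uniformly definable family $\mathcal F$ of proper subgroups with the following property. If a finite symmetric set $A\subseteq G$ lies in no member of $\mathcal F$ and $|A^3|\leqslant|A|^{1+\varepsilon}$, then
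\begin{enumerate}
\item $\langle A\rangle$ is finite, and its socle is a simple (twisted) Chevalley group contained in $A^6$,
\item $G$ is isomorphic to a Chevalley group over an algebraically closed field of positive characteristic.
\end{enumerate}
\end{thmsimple}

Conversely, the groups in $(b)$ have finite subgroups lying in no member of a given family $\mathcal F$ \cite[Proposition 3.5]{lp}. So they are characterized, among simple groups of finite Morley rank, by the failure of growth. In a counterexample to the Algebraicity Conjecture, every sufficiently general finite symmetric set would satisfy $|A^3|>|A|^{1+\varepsilon}$. We do not prove the conjecture itself, nor the pseudofiniteness of groups of fixed points.

Two ingredients of the linear proofs are unavailable to us. The first is the theory of maximal tori and regular semisimple elements, on which \cite{bgt1,ps} rely. We replace a maximal torus by a connected subgroup which is equal to its double connected centralizer. The second is the reduction in \cite{emps} to finite linear groups and their triangular sections. We replace it by a relative form of quasirandomness which is stable under central extensions. As in \cite{u}, the classification of finite simple groups is used.

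Section~\ref{prelim} fixes the setting and collects the known results which we need. Section~\ref{growth} deals with simple groups and contains the proof of Theorem~\ref{simple}. Section~\ref{quasi} develops tools for lifting finite normal subgroups through extensions, and does not involve Morley rank. Theorem~\ref{main} is proved in Section~\ref{proofmain}.

\section{Preliminaries}\label{prelim}

A subset $A$ of a group is \emph{symmetric} if $1\in A=A^{-1}$. We write $A^k$ for the set of products of $k$ elements of $A$, and $X^{\times r}$ for a cartesian power. For a subgroup $H$, the number of left cosets of $H$ which meet $A$ is $|AH/H|$.

\subsection{Finite sets and ultraproducts}

The following inequalities are standard (see \cite[Section 4.1]{emps}). The last assertion is Ruzsa's covering lemma.

\begin{fact}[Ruzsa, Helfgott]\label{ruzsa}
Let $A$ be a finite symmetric set, $H$ a subgroup and $j,k\geqslant1$. Then $|A^k|/|A|\leqslant(|A^3|/|A|)^k$, and
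\[
|A|\leqslant|AH/H|\,|A^2\cap H|,\qquad |A^jH/H|\,|A^k\cap H|\leqslant|A^{j+k}|.
\]
Consequently,
\[
\frac{|A^k\cap H|}{|A^2\cap H|}\leqslant\frac{|A^{k+1}|}{|A|},\qquad
\frac{|A^kH/H|}{|AH/H|}\leqslant\frac{|A^{k+2}|}{|A|}.
\]
Moreover, $A^k$ is covered by at most $|A^{k+1}|/|A|$ left translates of $A^2$.
\end{fact}

For a finite group $P$, let $m(P)$ be the least degree of a non-trivial irreducible complex character of $P$. Every proper subgroup of $P$ has index greater than $m(P)$.

\begin{fact}[Gowers \cite{gow}, Nikolov--Pyber \cite{np}]\label{gowers}
If $Y\subseteq P$ and $|Y|>|P|/m(P)^{1/3}$, then $Y^3=P$.
\end{fact}

We fix a group $G_0$ of finite Morley rank, in the pure group language, and its ultrapower $G_0^*$ with respect to a non-principal ultrafilter on $\mathbb N$. Outside the statements of the two theorems, \emph{definable} means interpretable with parameters in $G_0^*$. An ultraproduct of sets is \emph{internal}, and an ultraproduct of finite sets is \emph{hyperfinite}. Definable sets are internal. The cardinality of a hyperfinite set lies in the ultrapower of $\mathbb N$. We write $o(1)$ for an infinitesimal and $\st$ for the standard part.

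For internal groups, generated subgroups, commutator subgroups, socles, Sylow subgroups, automorphisms and representations are taken coordinatewise, and \L o\'s's Theorem is used without comment. The words \emph{finite}, \emph{nilpotent} and \emph{solvable} keep their ordinary meaning, and the exponent in $A^k$ is always an ordinary integer.

\begin{fact}[{U\u{g}urlu \cite[proof of Proposition 2.11]{u}}]\label{lie}
If an infinite ultraproduct $Q$ of non-abelian finite simple groups has finite centralizer dimension, then almost all of its factors are (twisted) Chevalley groups of one fixed type.
\end{fact}

For such a group, $\out(Q)$ is solvable of order $|Q|^{o(1)}$ (see \cite{carter}), and $m(Q)\geqslant|Q|^c$ for some real $c>0$ by Landazuri and Seitz \cite{ls}.

\subsection{Groups of finite Morley rank}

Our reference is \cite{bn}. The rank is definable and additive, definable subgroups satisfy the descending chain condition, and all subgroups have finite centralizer dimension. The smallest definable subgroup containing a set $X$ is denoted by $\defi(X)$, and $X$ is \emph{dense} in $G$ if $\defi(X)=G$. The hull of an abelian (resp.\ solvable) group is abelian (resp.\ solvable). A definable subgroup normalized by a dense set is normal. We write $C^\circ(X)$ for the connected component of the centralizer of $X$.

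The solvable radical of a definable group is definable and solvable. A non-trivial connected group with trivial radical has an infinite simple definable normal subgroup. The derived subgroup of a connected solvable group is definable and nilpotent. If $G_0$ is infinite and simple, then so is $G_0^*$.

An infinite definable field $F$ is an ultraproduct of fields $F_i$ interpretable in $G_0$. Almost all $F_i$ are infinite, by uniform finiteness, and hence algebraically closed, by Macintyre's theorem. We say that $F$ has \emph{positive internal characteristic} if almost all $F_i$ have positive characteristic.

\begin{fact}[{Zilber, see \cite[Theorem 9.1]{bn}}]\label{zilber}
Let an infinite abelian definable group $T$ act definably and faithfully on an infinite abelian definable group $V$ which has no proper infinite definable $T$-invariant subgroup. Then $V$ is the additive group of a definable field, and $T$ acts by scalars.
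\end{fact}

\begin{fact}[{Borovik--Burdges--Cherlin \cite[Proposition 1.1]{bbc}}]\label{bbc}
In a non-trivial connected group of finite Morley rank, every element has infinite centralizer.
\end{fact}

\begin{fact}[Poizat \cite{poizat}]\label{poizat}
Let $F$ be an infinite field of finite Morley rank and positive characteristic, possibly with additional structure. Every infinite simple definable subgroup of $\GL_n(F)$ is isomorphic to an algebraic group over $F$.
\end{fact}

For a non-empty definable subset $X$ of a definable group, the set
\[
\stab(X)=\{g \mid \rk(gX\mathbin{\triangle}X)<\rk X\}
\]
is a definable subgroup. Its rank is at most $\rk X$. Indeed, the pairs $(g,x)\in\stab(X)\times X$ with $gx\in X$ form a set of rank $\rk\stab(X)+\rk X$ which embeds in $X\times X$. The next lemma is well known.

\begin{lemma}\label{hull}
If a definable set $X$ contains a subgroup $\Sigma$, then $\rk X\geqslant\rk\defi(\Sigma)$.
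\end{lemma}

\begin{proof}
We may take $X\supseteq\Sigma$ of minimal rank and degree. For $g\in\Sigma$ the set $X\cap gX$ contains $\Sigma$, so $g\in\stab(X)$. Hence $\defi(\Sigma)\leqslant\stab(X)$.
\end{proof}

\section{Growth in simple groups}\label{growth}

Until Theorem~\ref{simple}, $G$ is an infinite simple definable group of rank $n$, and $A$ is a dense hyperfinite symmetric subset with $|A^3|\leqslant|A|^{1+o(1)}$. The set $A$ is infinite, since otherwise $A^3=A$ would be a finite subgroup. We put $\Gamma=\bigcup_kA^k$ and $q=|A|^{1/n}$. Following \cite{hr2,hr3}, for an internal set $X\subseteq G^{\times r}$ we define
\[
\delta(X)=\sup_k\ \st\frac{\log|X\cap(A^k)^{\times r}|}{\log q}.
\]
Clearly $\delta(X\cup Y)=\max(\delta(X),\delta(Y))$ and $\delta(X\times Y)=\delta(X)+\delta(Y)$. If $f\colon X\to Z$ is given by words with coefficients in $\Gamma$, then counting along a largest fibre gives
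\begin{equation}\label{fibre}
\delta(X)\leqslant\delta(Z)+\sup_{z\in Z}\delta(f^{-1}(z)).
\end{equation}
By Fact~\ref{ruzsa}, $\delta(G)=n$, and $|A^2\cap H|=q^{\delta(H)+o(1)}$ for every definable subgroup $H$. Also $\delta(H^\circ)=\delta(H)$, since $|A^4\cap H^\circ|\geqslant|A^2\cap H|/|H:H^\circ|$.

We begin with the Larsen--Pink inequality \cite{lp}. It was put in a model-theoretic form in \cite{hw} and applied to approximate subgroups in \cite{hr2}. We include a proof of the version we need, along the same lines.

\begin{lemma}\label{lp}
$\delta(X)\leqslant\rk X$ for every definable $X\subseteq G^{\times r}$.
\end{lemma}

\begin{proof}
Let $d_j$ be the supremum of $\delta(X)$ over the definable $X\subseteq G$ of rank at most $j$, so that $d_0=0$ and $d_n=n$. Put $\gamma=\max_{1\leqslant j\leqslant n}d_j/j$. Projecting along one coordinate, partitioning by the rank of the fibres and using \eqref{fibre}, we get by induction on $r$ that $\delta(X)\leqslant\gamma\rk X$ for all definable $X\subseteq G^{\times r}$.

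Assume that $\gamma>1$, and let $s$ be the largest index with $d_s=\gamma s$. Then $0<s<n$. Choose $0<c\leqslant\gamma$ with $d_j\leqslant\gamma j-c$ for $s<j\leqslant n$. There is a definable $Y\subseteq G$ of degree $1$ and rank at most $s$ with $\delta(Y)>\gamma s-c/2$. Necessarily $\rk Y=s$. For $g\in\Gamma$ define $f_g\colon Y\times Y\to G$ by $f_g(x,y)=xgy$. Its fibres have rank at most $s$. Let $E_g$ be the union of those of rank $s$.

We claim that $\rk E_g<2s$ for some $g\in\Gamma$. The intersection of the groups $g\stab(Y)g^{-1}$, for $g\in\Gamma$, is a proper definable subgroup normalized by $\Gamma$, so it is trivial. In an elementary extension, take independent generic elements $x,x',y$ of $Y$. If $\rk E_g=2s$, then the fibre of $f_g$ through $(x,y)$ has rank $s$, so it contains a point with first coordinate $x'$. This means that $g^{-1}x'^{-1}xg\cdot y\in Y$. As $y$ is generic over $x,x'$, we get $x'^{-1}x\in g\stab(Y)g^{-1}$. Finitely many of these groups already have trivial intersection, and $x\neq x'$. This proves the claim.

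For such a $g$ we have $\delta(E_g)\leqslant\gamma(2s-1)\leqslant 2\gamma s-c$. For $i<s$, the set $Z_i$ of points whose fibre has rank $i$ has rank at most $j=\min(n,2s-i)$, and $j>s$. By \eqref{fibre},
\[
\delta(f_g^{-1}(Z_i))\leqslant d_j+\gamma i\leqslant2\gamma s-c.
\]
Thus $2\delta(Y)=\delta(Y\times Y)\leqslant2\gamma s-c$, contrary to the choice of $Y$.
\end{proof}

We call a connected definable subgroup $H$ \emph{rich} if $\delta(H)=\rk H$.

\begin{lemma}\label{rich}
\begin{enumerate}
\item If $\bar h$ is a finite tuple from $\Gamma$, then $C^\circ(\bar h)$ is rich.
\item If $H$ is a connected definable subgroup and $\delta(H)>\rk H-1$, then $A^2\cap H$ is dense in $H$, and $C^\circ(H)$ is rich.
\end{enumerate}
\end{lemma}

\begin{proof}
$(a)$ The orbit of $\bar h$ under simultaneous conjugation has rank $n-\rk C_G(\bar h)$. By Lemma~\ref{lp}, the set $A$ meets at most $q^{n-\rk C_G(\bar h)+o(1)}$ cosets of $C_G(\bar h)$. Fact~\ref{ruzsa} gives $\delta(C_G(\bar h))\geqslant\rk C_G(\bar h)$, and Lemma~\ref{lp} gives the reverse inequality.

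$(b)$ A proper definable subgroup of $H$ has rank at most $\rk H-1$, so by Lemma~\ref{lp} it cannot contain $A^2\cap H$. Hence $C_G(H)=C_G(A^2\cap H)$. By the chain condition this is the centralizer of a finite tuple from $A^2$, and $(a)$ applies.
\end{proof}

The next lemma provides our substitute for a maximal torus.

\begin{lemma}\label{gap}
There is a rich subgroup $1<L<G$ such that every conjugate $L'$ of $L$ with $\delta(L')>\rk L-1$ is rich.
\end{lemma}

\begin{proof}
Among the non-trivial groups $C^\circ(\bar h)$, with $\bar h$ a finite tuple from $\Gamma$, choose $H=C^\circ(\bar h)$ of minimal rank. If $h\in\Gamma\cap H$, then $C^\circ(\bar h,h)$ is non-trivial by Fact~\ref{bbc} applied to $H$. So it equals $H$, and $h$ is central in $H$. By Lemma~\ref{rich}, $H$ is rich and $\Gamma\cap H$ is dense in it. Hence $H$ is abelian.

Put $L=C^\circ(H)$. It is rich, it contains $H$, and it is proper because $Z(G)=1$. From $H\leqslant C^\circ(L)$ we get $C^\circ(C^\circ(L))\leqslant L$, and therefore $C^\circ(C^\circ(L))=L$. The same identity holds for any conjugate $L'$. If $\delta(L')>\rk L-1$, then two applications of Lemma~\ref{rich}$(b)$ show that $C^\circ(L')$ is rich, and then that $L'$ is rich.
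\end{proof}

With this gap available, we can run the pivoting argument of \cite{hel,bgt1,ps}.

\begin{prop}\label{finite}
The internal group $\Lambda$ generated by $A$ is hyperfinite, of order $|A|^{1+o(1)}$. Its socle $Q$ is a dense subgroup of $G$ and an ultraproduct of simple (twisted) Chevalley groups of one type. Moreover, $\Lambda$ embeds in $\aut(Q)$ and $Q\subseteq A^6$.
\end{prop}

\begin{proof}
Let $L$ be as in Lemma~\ref{gap}, and put $\ell=\rk L$, $N=N_G(L)$ and $e=n-\rk N>0$. The set $\Omega$ of conjugates $L'$ of $L$ with $|A^2\cap L'|\geqslant q^{\ell-1/2}$ is internal. By Lemma~\ref{gap}, it is exactly the set of rich conjugates. Conjugation by an element of $A$ preserves $\delta$. So $\Omega$ is invariant under $A$ and, being internal, under $\Lambda$.

To count $\Omega$, put $r=n+1$. The tuples of $L^{\times r}$ which lie in some other conjugate of $L$ form a set of rank at most $n+r(\ell-1)=r\ell-1$. By Lemma~\ref{lp}, each $L'\in\Omega$ therefore contains $q^{r\ell+o(1)}$ tuples from $(A^2)^{\times r}$ which lie in no other conjugate. The minimum of this number over $\Omega$ is attained, so the estimate is uniform. All these tuples belong to $\bigcup_{g\in G}(L^g)^{\times r}$, which has rank at most $e+r\ell$. Using Lemma~\ref{lp} again, we see that $\Omega$ is hyperfinite and $|\Omega|\leqslant q^{e+o(1)}$.

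The hull of the kernel of the action of $\Lambda$ on $\Omega$ is normal in $G$ and contained in $N$, so the action is faithful. Hence $\Lambda$ is hyperfinite. We may now apply Lemma~\ref{lp} with $\Lambda$ in the role of $A$, and we obtain
\[
|\Lambda|^{e/n-o(1)}\leqslant|\Lambda:\Lambda\cap N|\leqslant|\Omega|\leqslant|A|^{e/n+o(1)}.
\]
Thus $|\Lambda|=|A|^{1+o(1)}$.

Let $Q$ be a simple direct factor of an internal minimal normal subgroup of $\Lambda$. As in \cite[Section 3]{u}, taking hulls along this subnormal chain gives $\defi(Q)=G$, and so $C_G(Q)=1$. Therefore $Q$ is non-abelian, it is the whole socle, and $\Lambda$ embeds in $\aut(Q)$. Fact~\ref{lie} applies to $Q$. Finally, $|A^2\cap Q|\geqslant|A|/|\Lambda:Q|=|Q|^{1-o(1)}$, so $Q\subseteq A^6$ by Fact~\ref{gowers}.
\end{proof}

\begin{prop}\label{linear}
$G$ embeds definably in a general linear group over an infinite definable field of positive internal characteristic.
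\end{prop}

\begin{proof}
The group $Q$ of Proposition~\ref{finite} has its standard embedding in $\mathbf X(k)$, where $\mathbf X$ is an adjoint Chevalley group and $k$ is an ultraproduct of fields $\overline{\mathbb F}_{p_i}$. Let $\mathbf T,\mathbf U,\mathbf U^-$ be the standard maximal torus and opposite maximal unipotent subgroups. Let $T,U,U^-$ be their intersections with $Q$, and put $B=TU$. We use two standard facts (see \cite{carter} and \cite[Section 3]{lp}). By the Bruhat decomposition, finitely many left translates of $U^-B$ cover $Q$. Since the orders of the underlying finite fields are unbounded, $T$ is Zariski dense in $\mathbf T(k)$ and $Q$ is Zariski dense in $\mathbf X(k)$.

\medskip\noindent
\textbf{Claim 1.} There are an infinite definable field $F$, an internal embedding $\iota\colon k\to F$, a root $\alpha$ and a definable homomorphism $\chi\colon\defi(B)\to F^\times$ which is trivial on $U$ and equals $\iota\circ\alpha$ on $T$.

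\medskip
Let $W$ be a minimal non-trivial internal $T$-invariant subgroup of $Z(U)$. The group $\mathbf U$ has a $\mathbf T$-invariant series whose factors are root groups. Hence $W$ embeds equivariantly in $k^+$, with $T$ acting through a root $\alpha$. As $\alpha(T)$ is infinite, so is $W$. By minimality $W\leqslant\defi(W)^\circ$, so $\defi(W)$ is connected. Let $V$ be the quotient of $\defi(W)$ by a proper connected definable $T$-invariant subgroup of maximal rank. By minimality again, $W$ embeds in $V$.

The group $U$ acts trivially on $V$, so $\defi(B)$ acts through an infinite abelian group. Fact~\ref{zilber} gives $F$ and $\chi$. For $\xi$ in the internal group ring $\mathbb Z[T]$, each of the conditions $\alpha(\xi)=0$ and $\chi(\xi)=0$ says that $\xi$ annihilates $W$. So $\alpha(\xi)\mapsto\chi(\xi)$ embeds a hyperfinite subfield of $k$ in $F$. We extend this embedding coordinatewise to $k$, and the claim follows. In particular, $F$ has positive internal characteristic.

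\medskip\noindent
\textbf{Claim 2.} The image of $J=\defi(U^-)\cap\defi(B)$ under $\chi$ is finite.

\medskip
Choose $t\in T$ on which no root takes the value $1$. Then $u\mapsto[u,t]$ is injective on the hyperfinite set $U^-$, hence bijective. By Lemma~\ref{hull}, the image of $\defi(U^-)$ under the same map has full rank. So the centralizer of $t$ in $\defi(U^-)$ is finite. Now $u\mapsto[u,t]$ sends $J$ into $J\cap\ker\chi$ with finite fibres, which proves the claim.

\medskip
Put $e=|\chi(J)|$. The formula $\varphi(ub)=\chi(b)^e$ gives a well-defined definable function on $\defi(U^-)\defi(B)$. Let $\psi$ be the non-constant regular function $\psi(u^-tu)=\alpha(t)^e$ on the big cell of $\mathbf X(F)$. We also write $\iota$ for the induced map $\mathbf X(k)\to\mathbf X(F)$. Then $\varphi=\psi\circ\iota$ on $U^-B$.

Let $D\leqslant G\times\mathbf X(F)$ be the hull of the graph of $\iota|_Q$. It projects onto $G$, with kernel $1\times D_0$, say. Let $E$ be the set of $(g,x)\in D$ for which $\varphi(g)$ and $\psi(x)$ are defined and equal. Finitely many translates of $E$ cover the graph, so $\rk E=\rk D$ by Lemma~\ref{hull}. Considering a fibre of $E$ over $G$, we find a subset of full rank in a coset of $D_0$ on which $\psi$ is constant. Finitely many translates of this subset cover $D_0$, so $D_0$ is not Zariski dense.

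The Zariski closure of $D_0$ is normalized by $\iota(Q)$, hence normal in the simple group $\mathbf X(F)$. Therefore $D_0=1$, and $D$ is the graph of a non-trivial definable homomorphism $G\to\mathbf X(F)$. It is injective because $G$ is simple.
\end{proof}

\begin{theorem}\label{simple}
For every infinite simple group $G$ of finite Morley rank there are $\varepsilon>0$ and a uniformly definable family $\mathcal F$ of proper subgroups with the following property. If a finite symmetric set $A\subseteq G$ lies in no member of $\mathcal F$ and $|A^3|\leqslant|A|^{1+\varepsilon}$, then
\begin{enumerate}
\item $\langle A\rangle$ is finite, and its socle is a simple (twisted) Chevalley group contained in $A^6$,
\item $G$ is isomorphic to a Chevalley group over an algebraically closed field of positive characteristic.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $G_0=G$ and enumerate the formulas of the group language. Let $\mathcal F_i$ consist of the proper subgroups defined by instances of the first $i$ formulas. If the theorem fails, choose a counterexample $A_i$ for $\varepsilon=1/i$ and $\mathcal F=\mathcal F_i$. The ultraproduct $A$ is dense in $G_0^*$ and satisfies $|A^3|\leqslant|A|^{1+o(1)}$. By Proposition~\ref{finite}, $(a)$ holds for almost all $A_i$. By Proposition~\ref{linear}, $G$ is definably linear over an infinite interpretable field of positive characteristic, so $(b)$ holds by Fact~\ref{poizat}. This is a contradiction.
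\end{proof}

\section{Quasirandom normal subgroups}\label{quasi}

To obtain polynomial bounds we need a finer scale than $\delta$. From now on we fix $K\geqslant2$ in the ultrapower of $\mathbb R$. A positive number is \emph{small} if it is at most $K^k$ for some $k\in\mathbb N$, and \emph{large} otherwise.

\begin{definition}
A \emph{pair} $(\Lambda,A)$ consists of an internal group $\Lambda$ and a hyperfinite symmetric set $A$ which generates it internally, such that $|A^3|/|A|$ is small. An internal subset of $\Lambda$ is \emph{bounded} if it lies in some $A^k$. We write $\Gamma=\bigcup_kA^k$.
\end{definition}

Let $(\Lambda,A)$ be a pair. By Fact~\ref{ruzsa}, its image in an internal quotient is a pair. So is $(\langle A^k\cap H\rangle,A^k\cap H)$, for any internal subgroup $H$ and any $k\geqslant2$. Apart from $\Gamma$, all groups in this section are internal.

Let $\chi$ be the character of an (internally) finite-dimensional unitary representation of a normal subgroup of $\Lambda$, and let $\chi^A$ be the set of its conjugates by elements of $A$. We call $\chi$ \emph{small} if $\chi(1)|\chi^A|$ is small. Small characters are closed under products, complex conjugation, taking irreducible constituents, and restriction to normal subgroups of $\Lambda$. By Fact~\ref{ruzsa}, applied to the stabilizer of $\chi$, they are also closed under conjugation by elements of $A$.

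\begin{definition}
A hyperfinite normal subgroup $H$ of $\Lambda$ is \emph{quasirandom} if all its non-trivial irreducible characters have large degree. It is \emph{relatively quasirandom} if none of them is small.
\end{definition}

If $M\leqslant H$ are normal in $\Lambda$ and both $M$ and $H/M$ are relatively quasirandom, then so is $H$. Indeed, a small character of $H$ must be trivial on $M$.

We first give two criteria for a subgroup to be bounded. The second refines the multiplicity argument behind Fact~\ref{gowers}.

\begin{lemma}\label{spectral}
Let $H\nsg L\leqslant\Lambda$ with $H$ hyperfinite, and let $\nu$ be an internal probability measure on a bounded subset of $L$. Suppose that there is a large number $R$ such that $\|\rho(\nu)\|\leqslant1/R$ for every irreducible unitary representation $\rho$ of $L$ which is non-trivial on $H$. Then $H$ is bounded.
\end{lemma}

\begin{proof}
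Let $e_H$ be the uniform measure on $H$, a central idempotent of the group algebra of $L$. The element $(1-e_H)\nu$ has norm at most $1/R$ in every irreducible unitary representation of $L$. The same bound then holds in every unitary representation, and in particular in $\ell^2(\Lambda)$.

Say $\nu$ is supported in $A^k$, and put $f=\nu*1_A$. This function is supported in $A^{k+1}$ and has sum $|A|$, so $\|f\|_2^2\geqslant|A|^2/|A^{k+1}|$. As $R$ is large,
\[
\|f-e_H*f\|_2\leqslant|A|^{1/2}/R<\tfrac12\|f\|_2.
\]
Hence $\|hf-f\|_2<\|f\|_2$ for all $h\in H$. The supports of $f$ and of its translate $hf$ must therefore meet, and $H\subseteq A^{2k+2}$.
\end{proof}

\begin{lemma}\label{average}
Let $Z$, $H$ and $L$ be normal subgroups of $\Lambda$ with $Z,H\leqslant L$. Assume that $Z$ is central in $\Lambda$, that $L/Z$ is hyperfinite and that $H$ is relatively quasirandom. If some bounded set $X\subseteq L$ maps injectively to $L/Z$ and $|L/Z|/|X|$ is small, then $H$ is bounded.
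\end{lemma}

\begin{proof}
Let $\mu$ be the uniform measure on $X$, and let $\nu$ be the average of the conjugates of $\mu^**\mu$ by the elements of $A$. Let $\rho$ be an irreducible unitary representation of $L$, of degree $d_\rho$, and let $\psi$ be the character by which $Z$ acts. Computing the trace of $\mu^**\mu$ in $\operatorname{Ind}_Z^L\psi$, we get
\[
\sum_{\tau}d_\tau\|\tau(\mu)\|_{\mathrm{HS}}^2=\frac{|L/Z|}{|X|},
\]
where $\tau$ runs over the irreducible representations of $L$ lying over $\psi$. All the conjugates $\rho^a$ occur among these, since $Z$ is central in $\Lambda$. By Fact~\ref{ruzsa}, each isomorphism type arises for at most $|A^3|/|\rho^A|$ elements $a\in A$. Therefore
\[
\|\rho(\nu)\|\leqslant\frac1{|A|}\sum_{a\in A}\|\rho^a(\mu)\|_{\mathrm{HS}}^2
\leqslant\frac{|A^3|}{|A|}\cdot\frac{|L/Z|}{|X|}\cdot\frac1{d_\rho|\rho^A|}.
\]
If $\rho$ is non-trivial on $H$, then $d_\rho|\rho^A|$ is large. The minimum of these integers is attained, so Lemma~\ref{spectral} applies.
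\end{proof}

We now lift bounded normal subgroups from quotients.

\begin{lemma}\label{lift}
Let $M\leqslant N$ be normal subgroups of $\Lambda$ with $\Gamma\cap N\subseteq M$, and let $\bar H$ be a bounded normal subgroup of $\bar\Lambda=\Lambda/N$. Let $X$ be a bounded set of representatives for $\bar H$. Then $L=XM$ is a normal subgroup of $\Lambda$, and the projection induces an isomorphism $L/M\cong\bar H$. If $\bar\Lambda/\bar H$ is nilpotent, then so is $\Lambda/L$.
\end{lemma}

\begin{proof}
Let $\Gamma_1$ be the group of elements of $\Gamma$ which map into $\bar H$. It is normalized by $A$, and $\Gamma_1=X(\Gamma\cap N)$. So the internal set $XM$ equals $\Gamma_1M$, and it is a normal subgroup of $\Lambda$ which meets $N$ in $M$. If $\bar\Lambda/\bar H$ has class $c$, then the commutators of weight $c+1$ in elements of $A$ lie in $\Gamma_1$. Hence $\Lambda/L$ has class at most $c$.
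\end{proof}

\begin{lemma}\label{central}
Let $Z$ be a central subgroup of $\Lambda$, and let $\bar H=L/Z$ be a bounded relatively quasirandom normal subgroup of $\Lambda/Z$. Then $H=[L,\Lambda]$ is bounded and relatively quasirandom, and $L=HZ$.
\end{lemma}

\begin{proof}
The characters of $\bar H/[\bar H,\Lambda]$ are small, so $\bar H=[\bar H,\Lambda]$. Thus $L=HZ$ and $H=[H,\Lambda]$.

To see that $H$ is hyperfinite, we work in one coordinate. There are finitely many commutators $[l,a]$ with $l\in L$ and $a\in A$. The subgroup they generate is normalized by $A$, because $h^a=h[h,a]$, so it equals $H$. Thus $H$ is finitely generated and central-by-finite. By Schur's theorem, its torsion elements form a finite subgroup with free abelian quotient $W$. The group $\Lambda$ centralizes a subgroup of finite index in $W$, hence all of $W$. So $W=[W,\Lambda]=1$.

Let $\chi$ be a small irreducible character of $H$. Then $\chi\bar\chi$ is a small character of $H/(H\cap Z)\cong\bar H$, so all its constituents are trivial. The trivial character occurs in it exactly once, so $\chi$ is linear. For $a\in A$, the linear character $\chi^a\bar\chi$ is also small and factors through $\bar H$, so it is trivial. Hence $\chi$ is $\Lambda$-invariant, and it is trivial on $[H,\Lambda]=H$. This shows that $H$ is relatively quasirandom. Lemma~\ref{average}, applied to a bounded set of representatives for $\bar H$, shows that it is bounded.
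\end{proof}

The first paragraph of the next proof is a form of the affine conjugating trick of \cite{emps}. Thanks to Lemma~\ref{spectral}, we need no bound on the number of generators of $\bar P$.

\begin{lemma}\label{abelian}
Let $N$ be an abelian normal subgroup of $\Lambda$. Every bounded quasirandom normal subgroup $\bar P$ of $\Lambda/N$ is the image of a bounded quasirandom normal subgroup of $\Lambda$.
\end{lemma}

\begin{proof}
We write $N$ additively, as a $\bar P$-module. The union $B$ of the $\bar P$-conjugates of $A^4\cap N$ is bounded. Let $M$ be the set of $v\in N$ for which $\{v^x-v\mid x\in\bar P\}$ is bounded. It is a subgroup, it is normalized by $A$, and it contains $\Gamma\cap N$. We show that it is internal. Let $v\in M$. By the covering statement in Fact~\ref{ruzsa}, there is $Y\subseteq\bar P$, with $|\bar P|/|Y|$ small, such that $v^x-v^y\in A^4\cap N$ for all $x,y\in Y$. Then $v^z-v\in B$ for all $z\in YY^{-1}$. Fact~\ref{gowers} gives $(YY^{-1})^3=\bar P$, and $v^{xy}-v=(v^x-v)^y+(v^y-v)$. Therefore
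\[
M=\{v\in N\mid v^x-v\in B+B+B\text{ for all }x\in\bar P\}.
\]
So $M$ is internal and normal in $\Lambda$.

The group $M_0=[M,\bar P]$ is the sum of the subgroups $[M,x]$, which lie in $B+B+B$, so it is hyperfinite. Let $\nu$ be the average over $x\in\bar P$ of the uniform measures on $[M,x]$. For a linear character $\psi$ of $M$, the number $\psi(\nu)$ is the proportion of elements of $\bar P$ which fix $\psi$. If $\psi$ is non-trivial on $M_0$, this is at most $1/m(\bar P)$. By Lemma~\ref{spectral}, $M_0$ is bounded.

Let $L=XM$ be given by Lemma~\ref{lift}. Choose $k\geqslant2$ with $X\cup M_0\subseteq A^k$, and put $L_1=\langle A^k\cap L\rangle$. Then $L_1/M_0$ is a central extension of $\bar P$, and it forms a pair with the image of $A^k\cap L$. Put $P=L_1'M_0$. By Lemma~\ref{central} for this pair, $P/M_0$ is bounded, relatively quasirandom and maps onto $\bar P$. Since $L_1$ acts on it by inner automorphisms, it is quasirandom. As $L=L_1M$ and $M/M_0$ is central in $L/M_0$, we have $P=L'M_0$. Thus $P$ is a bounded normal subgroup of $\Lambda$.

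Finally, consider an irreducible character of $P$ of small degree. Its constituents on $M_0$ form a $\bar P$-orbit of small size, so they are fixed by $\bar P$. Since $\bar P$ is perfect, $[M_0,\bar P]=M_0$. So the character factors through $P/M_0$, and it is trivial.
\end{proof}

\section{Proof of the main result}\label{proofmain}

We now combine the two preceding sections.

\begin{theorem}\label{main}
For every group $G$ of finite Morley rank there is an integer $C$ with the following property. If $K\geqslant 2$ and $A$ is a finite symmetric subset of $G$ with $|A^3|\leqslant K|A|$, then there are subgroups $H\nsg\Delta\leqslant\langle A\rangle$ such that
\begin{enumerate}
\item $A$ is covered by at most $K^C$ left cosets of $\Delta$,
\item $\Delta/H$ is nilpotent of class at most $C$,
\item $H\subseteq A^C$.
\end{enumerate}
If $G$ interprets no infinite field of positive characteristic, then one can take $H=1$.
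\end{theorem}

Let $G$ be a definable group, and let $(\Lambda,A)$ be a pair with $\Lambda\leqslant G$. We say that the pair is \emph{spread out} in $G$ if $|AG_1/G_1|$ is large for every proper definable subgroup $G_1$. In this case $G$ is connected, $A$ is dense, and the image of the pair in any definable quotient of $G$ is spread out. As in \cite{emps}, we treat the perfect and the solvable parts separately.

\begin{lemma}\label{perfect}
Let $(\Lambda,A)$ be spread out in a non-solvable definable group $G$. Then $\Lambda$ has a non-trivial bounded quasirandom normal subgroup. Moreover, there is an infinite definable field of positive internal characteristic.
\end{lemma}

\begin{proof}
We use induction on $\rk G$. Let $R$ be the solvable radical of $G$. Applying Lemma~\ref{abelian} along the derived series of $\Lambda\cap R$, we may assume that $R=1$. Let $S$ be an infinite simple definable normal subgroup of $G$.

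\medskip\noindent
\textbf{Case 1.} $\Gamma\cap S=1$.

The dense subgroup $\Gamma$ is not solvable and embeds in $G/S$. So the inductive hypothesis applies to $G/S$, and we conclude by Lemma~\ref{lift} with $N=\Lambda\cap S$ and $M=1$.

\medskip\noindent
\textbf{Case 2.} $\Gamma\cap S\neq1$.

Put $A_k=A^k\cap S$. A non-trivial element of $\Gamma\cap S$ has a proper centralizer in $G$, so it has a large number of $A$-conjugates. Hence $|A_k|$ is large from some $k$ on. The groups $\defi(A_k)^\circ$ increase with $k$, so they stabilize. Their final value is non-trivial and normalized by $A$, so it is $S$. Fix $k\geqslant2$ such that $A_k$ is large and dense in $S$. The ratios $|A_j|/|A_k|$ are small, hence at most $|A_k|^{o(1)}$. So the results of Section~\ref{growth} apply to $S$, with either $A_k$ or $A_{k+2}$ in the role of $A$. Proposition~\ref{linear} provides the field.

Let $Q$ and $Q_1$ be the socles of $\langle A_k\rangle$ and $\langle A_{k+2}\rangle$. By Proposition~\ref{finite}, both have order $|A_k|^{1+o(1)}$, the group $Q$ is bounded, and $m(Q)$ is large. For $a\in A$, the group $Q^a$ is a perfect subgroup of $\langle A_{k+2}\rangle$. Since $\out(Q_1)$ is solvable, $Q^a\leqslant Q_1$. The index is $|Q_1|^{o(1)}<m(Q_1)$, so $Q^a=Q_1$. As this includes the case $a=1$, the group $Q$ is normal in $\Lambda$.
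\end{proof}

The claim in the next proof is a sum-product argument of the kind used by Gill and Helfgott \cite{gh}.

\begin{lemma}\label{solvable}
Let $(\Lambda,A)$ be spread out in a solvable definable group $G$. Then $\Lambda$ has a bounded relatively quasirandom normal subgroup $H$ with $\Lambda/H$ nilpotent. If there is no infinite definable field of positive internal characteristic, then one can take $H=1$.
\end{lemma}

\begin{proof}
We use induction on $\rk G$. By Lemma~\ref{central}, the statement for $G/Z(G)$ implies the statement for $G$. Since $G$ is connected, $G/Z(G)$ has smaller rank or trivial centre. So we may assume that $G\neq1$ and $Z(G)=1$.

Let $V$ be a minimal non-trivial definable normal subgroup of $G$. It is not central, so it is infinite and contained in $G'$. As $G'$ is nilpotent, $V\leqslant Z(G')$. By Fact~\ref{zilber}, $V$ is the additive group of a definable field $F$ on which $G$ acts by scalars. The set $\Theta\subseteq F^\times$ of scalars induced by $A$ is large. Put $N=\Lambda\cap V$ and $B=A^2\cap V$.

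\medskip\noindent
\textbf{Claim.} There is a bounded relatively quasirandom normal subgroup $M$ of $\Lambda$ with $\Gamma\cap N\subseteq M\leqslant N$.

\medskip
Choose an internal $\Theta_0\subseteq\Theta$ of small size with $|\Theta_0||B|>|A^{48}\cap V|$. Let $M$ be the internal set of all $v\in N$ such that $\theta v\in B+B$ for some non-zero $\theta\in\Theta_0-\Theta_0$. We call $\theta$ a witness for $v$. For $v\in N$ we have the implication
\begin{equation}\label{pivot}
\lambda(\Theta_0v+B)\subseteq A^{48}\text{ for some }\lambda\in F^\times\quad\Longrightarrow\quad v\in M,
\end{equation}
because the map $(x,b)\mapsto xv+b$ cannot then be injective on $\Theta_0\times B$.

Multiplication by an element of $\Theta$ sends $A^j\cap V$ into $A^{j+2}$, and multiplication by a witness sends it into $A^{2j+4}$. Let $v,w\in M$ have witnesses $\theta,\theta'$. Then
\[
\theta\theta'\bigl(\Theta_0(v+w)+B\bigr)\subseteq A^{14}A^{14}A^{20},
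\]
so $v+w\in M$ by \eqref{pivot}. Taking $\lambda=\theta$ shows that $\Theta v\subseteq M$, and taking $\lambda=1$ shows that $B\subseteq M$. Also $M=-M$. Thus $M$ is a normal subgroup of $\Lambda$. Since $|M|\leqslant|\Theta_0|^2|B+B|$, it is hyperfinite and $|M|/|B|$ is small.

For distinct $x,x'\in\Theta$, multiplication by $x-x'$ is injective on $M$, so $(x-x')M=M$. Therefore a non-trivial linear character of $M$ has $|\Theta|$ distinct $A$-conjugates, and $M$ is relatively quasirandom. It is bounded by Lemma~\ref{average}, with $Z=1$, $L=H=M$ and $X=B$. If $v\in\Gamma\cap N$, then $\Theta v+B$ is bounded, so it has fewer than $|\Theta||B|$ elements. Hence $(x-x')v\in B+B\subseteq M$ for some distinct $x,x'\in\Theta$, and so $v\in M$. This proves the claim.

\medskip
The inductive hypothesis for $G/V$ gives a subgroup $\bar H$ of $\Lambda/N$. Let $H=XM$ be its lift from Lemma~\ref{lift}. It is bounded and normal, with nilpotent quotient. It is relatively quasirandom because $M$ and $H/M\cong\bar H$ are. Finally, if $M\neq0$, then $F$ has positive internal characteristic. This gives the last assertion.
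\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We first prove the following statement about a pair $(\Lambda,A)$ in a definable group $G_1$.

\medskip\noindent
$(*)$ \emph{There are internal subgroups $H\nsg\Delta\leqslant\Lambda$ such that $|A\Delta/\Delta|$ is small, $\Delta/H$ is nilpotent and $H$ is bounded. If there is no infinite definable field of positive internal characteristic, then one can take $H=1$.}

\medskip
We use induction on the rank and degree of $G_1$. Suppose that $|AG_2/G_2|$ is small for some proper definable subgroup $G_2$. Then $A$ is covered by a small number of left translates of $A^2\cap G_2$, and it suffices to apply the inductive hypothesis to this set. So we may assume that the pair is spread out in $G_1$. If $G_1$ is solvable, Lemma~\ref{solvable} gives $(*)$ with $\Delta=\Lambda$.

Assume that $G_1$ is not solvable, and let $R$ be its solvable radical. By Lemma~\ref{perfect}, the last sentence of $(*)$ is vacuous, and $\Lambda$ has a non-trivial bounded quasirandom normal subgroup $P$. Being perfect, $P$ is not contained in $R$. Choose a Sylow subgroup $S$ of $P$ with $SR/R\neq1$. The hull of $Z(SR/R)$ is non-trivial and abelian, so it is not normal in $G_1/R$. The preimage $G_2$ of its normalizer is therefore a proper definable subgroup of $G_1$, and it contains $N_\Lambda(S)$.

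The Frattini argument gives $\Lambda=N_\Lambda(S)P$. Since $P$ is bounded, there is $k\geqslant2$ with
\[
A\subseteq(A^k\cap G_2)P.
\]
The inductive hypothesis, applied to $A^k\cap G_2$, gives subgroups $H_2\nsg\Delta_2$. Put $H=H_2P$ and $\Delta=\Delta_2P$. Then $H$ is bounded, $\Delta/H$ is a quotient of $\Delta_2/H_2$, and $|A\Delta/\Delta|$ is small. This proves $(*)$.

Now take $G_0=G$ and suppose that the theorem fails. For each $i$, choose $K_i$ and $A_i$ for which the conclusion fails with $C=i$. Let $K$, $A$ and $\Lambda$ be the ultraproducts of the $K_i$, the $A_i$ and the $\langle A_i\rangle$. Then $(\Lambda,A)$ is a pair in $G_0^*$. By $(*)$ and \L o\'s's Theorem, one integer $C$ works for almost all $i$, which is a contradiction.
\end{proof}

\begin{remark}
For $(a)$--$(c)$, the proof uses only that the ambient ultraproduct has finite Morley rank. It therefore applies to ultraproducts of the groups $\GL_n(F_i)$, with $n$ fixed and the $F_i$ algebraically closed, and gives a new proof of the polynomial bound of \cite{emps}, uniformly in the field. In that case \cite{emps} obtains in addition that $\Delta$ is normal in $\langle A\rangle$ and that $\Delta/H$ has class less than $n$. We do not claim these two refinements here.
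\end{remark}

\end{document}
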